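# Algebraic surfaces and quasiconformal homeomorphisms

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

Gauge theory recovers much of the birational geometry of a complex surface from its smooth structure. Let $X$ be a compact Kähler surface of nonnegative Kodaira dimension. After a deformation, it is the blowup of a minimal surface $X_0$ at $\ell$ distinct points. Its canonical class is
$$K=K_0+E_1+\dots+E_\ell,$$
where $K_0$ is pulled back from $X_0$ and the $E_i$ are the classes of the exceptional curves. Friedman and Morgan [12, Theorem 1.1 and Corollary 1.3], and independently Brussee [2], proved that orientation-preserving diffeomorphisms preserve $\pm K_0$ and the set of classes $\pm E_i$. By Freedman's work [9], this is false for homeomorphisms.

In this paper we prove it, up to torsion, for quasiconformal homeomorphisms. An orientation-preserving homeomorphism $f$ of closed oriented Riemannian 4-manifolds is *quasiconformal* if it is of class $W^{1,4}$ and $|Df|^4\le C\det Df$ almost everywhere, for some constant $C$. The condition is independent of the metrics and is preserved by composition and inversion. It holds for every orientation-preserving bi-Lipschitz homeomorphism. Primes will denote the objects attached to a second manifold $X'$.

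**Theorem 1.1.** *Let $X$ be a compact Kähler surface of nonnegative Kodaira dimension, let $X'$ be a compact complex surface, and let $f\colon X\to X'$ be a quasiconformal homeomorphism. Then $X$ and $X'$ have the same Kodaira dimension, $\ell=\ell'$, and after renumbering*
$$f^*E_i'=\pm E_i,\qquad f^*K_0'=\pm K_0$$
*modulo torsion. If $b_1(X)=0$, for example if $X$ is of general type with $p_g=0$, then the first equation holds in $H^2(X;\mathbb Z)$ and the second holds up to twice a torsion class.*

Thus, if $H_1(X;\mathbb Z)$ is torsion free or is killed by $2$, the conclusion is exactly that of [12]. In general we do not know how to remove the torsion; see Section 8.

Most of the theorem is symplectic. A closed symplectic 4-manifold which is not rational or ruled also has a minimal model, classes $K_0$ and $E_i$, and a Kodaira dimension. The last is $0$ if $K_0$ is torsion, $2$ if $K_0^2>0$, and $1$ otherwise.

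**Theorem 1.2.** *Let $f\colon X\to X'$ be a quasiconformal homeomorphism of closed symplectic 4-manifolds, and suppose that $X$ is not rational or ruled. Then neither is $X'$, the Kodaira dimensions agree, $\ell=\ell'$, and after renumbering $f^*E_i'=\pm E_i$ modulo torsion. If $b^+(X)=1$ or $X$ is Kähler, then also $f^*K_0'=\pm K_0$ modulo torsion.*

Both theorems come from an adjunction inequality.

**Theorem 1.3.** *Let $(X,\omega)$ be a closed symplectic 4-manifold with canonical class $K$, let $Y$ be a smooth 4-manifold, and let $f\colon Y\to X$ be a quasiconformal homeomorphism. Let $\Sigma\subset Y$ be a smooth closed connected oriented surface with $\Sigma^2>0$. Suppose that $b^+(X)>1$, or that $f_*[\Sigma]$ is dual to a positive multiple of $[\omega]$. Then*
$$2g(\Sigma)-2\ \ge\ \Sigma^2+K\cdot f_*[\Sigma].$$

For example, the Thom conjecture holds in every smooth manifold quasiconformally homeomorphic to $\mathbb{CP}^2$. We shall also deduce:

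**Corollary 1.4.** *Quasiconformally homeomorphic Kähler surfaces have the same plurigenera $P_n$ for all $n\ge1$.*

**Corollary 1.5.** *Let $X$ be as in (1.2). If $X$ is quasiconformally homeomorphic to $M\#\overline{\mathbb{CP}}{}^2$ with $M$ smooth, then the generator of $H^2(\overline{\mathbb{CP}}{}^2)$ corresponds to some $\pm E_j$ modulo torsion. In particular $X$ is not minimal.*

The proofs in [12] and [2] use the Seiberg–Witten equations. These are not available here, since the pullback of a metric by $f$ is only measurable and has no scalar curvature. Donaldson and Sullivan [7] showed that the instanton equation does make sense in this setting, and found homeomorphic smooth 4-manifolds which are not quasiconformally homeomorphic. The closest earlier result on the canonical class known to us is Pugh's [25]: for simply connected complex surfaces, the vanishing of $c_1$ is a quasiconformal invariant.

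In Section 3 we use the analysis of [7] and an approximation argument to compare the Donaldson polynomials of $X$ and $X'$. For $b_1=0$ and $b^+>1$, these polynomials are known to detect the canonical class [15], [26]. To reach all cases, including the case $p_g=0$ which is the subject of [12], we show in Section 4 that their rate of growth on the fiber of a Lefschetz pencil determines the genus of the fiber. No wall-crossing formula is needed. This use of pencils follows Ozsváth–Szabó [24], Kronheimer–Mrowka [16] and Sivek [26]. The numerical arguments of Section 5 are modeled on [12] and [2].

## 2. Donaldson invariants.

We recall the definition of the invariants [6], [15, §2] and put it in a form which uses only the topology of the moduli spaces. We identify $H_2$ with $H^2$ throughout.

In this section and the next, $X$ is a closed connected oriented smooth 4-manifold with $b^+>0$ and $b^+-b_1$ odd. Fix a homology orientation and a class $w\in H^2(X;\mathbb Z)$ which is odd on some spherical class. Let $\mathfrak g$ be the adjoint bundle of a $U(2)$-bundle with $c_1=w$ and $c_2-\frac14w^2=k$. For a metric $g$, let $M_k(g)$ be the space of anti-self-dual connections on $\mathfrak g$, modulo gauge transformations of determinant one. None of these connections is flat. The formal dimension is
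$$2d=8k-3(1-b_1+b^+).$$
Call $g$ *good* if every point of $M_{k-j}(g)$, $j\ge0$, is irreducible and regular. A generic metric is good [15, §2], and then $M_k(g)$ is an oriented manifold [3].

Let
$$\overline M=\coprod_{j\geq 0}M_{k-j}\times\operatorname{Sym}^jX$$
be the compact metrizable space of ideal instantons, and put $\partial M=\overline M-M_k$. We call the $j$ points of $X$ the *bubbles*. For a compact set $T\subset X$, let $C(T)\subset\partial M$ be the closed set of ideal instantons with a bubble in $T$.

There is a universal $SO(3)$-bundle $\mathbb P$ over $(\overline M-C(T))\times T$. Indeed, an irreducible connection stays irreducible on the complement of small balls around the bubbles, so locally $\mathbb P$ is pulled back from the universal bundle for that complement. For $h\in H_2(T;\mathbb Z)$, let $\mathcal L(T,h)$ be the line bundle on $\overline M-C(T)$ with first Chern class $-p_1(\mathbb P)/h$.

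Given $(T_1,h_1),\dots,(T_d,h_d)$, an *admissible system* is a collection of continuous sections $s_i$ of $\mathcal L(T_i,h_i)$ such that the open sets $\{s_i\ne0\}$ cover $\partial M$. The section $(s_1,\dots,s_d)$ then has compact zero set in $M_k$, and so it has an Euler number.

In the usual definition one represents the $h_i$ by surfaces in general position. One takes $T_i$ to be a neighborhood of the $i$th surface together with loops generating $H_1(X)$, with no three $T_i$ meeting. The $s_i$ are generic sections pulled back from the irreducible connections over $T_i$. This *standard system* is admissible, because $j$ bubbles meet at most $2j$ of the $T_i$, while at most $d-4j$ of the sections vanish at a point of $M_{k-j}$. Its Euler number is $4^dD^w_g(h_1\cdots h_d)$, where $D^w_g$ is the Donaldson polynomial.

**Lemma 2.1.** *Suppose that $g$ is good and that each $h_i$ comes from the interior of $T_i$. Then every admissible system has Euler number $4^dD^w_g(h_1\cdots h_d)$.*

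*Proof.* Represent the $h_i$ by smooth surfaces $\Sigma_i\subset T_i$ in general position. The bundle $\mathcal L(T_i,h_i)$ is the restriction of $\mathcal L(\Sigma_i,[\Sigma_i])$. After multiplication by a positive function, $s_i$ extends by zero to a continuous section of the latter. The same applies to a standard system for the $\Sigma_i$. It therefore suffices to compare two admissible systems $s,s'$ with $T_i=\Sigma_i$.

For $I\subset\{1,\dots,d\}$, let $S_I$ be the set of points of $\partial M$ which lie in $C(\Sigma_i)$ exactly for $i\in I$. It is a countable union of compact pieces of manifolds of dimension at most $2d-4-2|I|$. Hence
$$\dim\bigl(S_I\times(0,1)\bigr)<2(d-|I|).$$
Consider homotopies $(1-t)s+ts'+t(1-t)\sigma_t$, with $\sigma$ bounded and continuous. By general position and the Baire category theorem, we can choose $\sigma$ so that, for every $I$, the components with $i\notin I$ have no common zero on $S_I\times(0,1)$. The homotopy is then admissible for all $t$, so its zero set in $M_k\times[0,1]$ is compact. ∎

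If $b^+>1$, the polynomial is independent of $g$ and we write it $D^w_X$. To include the case $b^+=1$, let $F$ be an integral class with $F^2=0$ and $w\cdot F$ odd. Let $\|F\|_g$ be the least $L^2$ norm of a closed 2-form representing $F$. Call $g$ *$F$-small* if $4k\|F\|_g^2<1$.

**Lemma 2.2.** *An $F$-small metric has no reducible instantons of instanton number at most $k$. The $F$-small metrics form a connected open set. This set contains the metrics with a sufficiently long neck $\Sigma\times S^1\times[0,R]$ around any surface $\Sigma$ representing $F$.*

*Proof.* A reducible instanton gives an anti-self-dual class $\xi\equiv w \bmod 2$ with $\|\xi\|^2=-\xi^2\le4k$. Then $|\xi\cdot F|<1$, although $\xi\cdot F$ is odd. This proves the first statement. On a long neck, $F$ is represented by a form $\chi(t)\,dt\wedge d\theta$ of squared norm $O(1/R)$, which proves the last.

Now let $g_0,g_1$ be $F$-small, with harmonic representatives $\phi_0,\phi_1$ of $F$. Take a connected surface $\Sigma$ representing $F$. Since $F^2=0$, we have $\phi_j=d\theta_j$ near $\Sigma$. In codimension two there are cutoff functions $\chi$, equal to $1$ near $\Sigma$, of arbitrarily small $W^{1,2}$ norm. Subtracting $d(\chi\theta_j)$, we may assume that both $\phi_j$ vanish on a tube $U=\Sigma\times D^2$ and still satisfy $4k\|\phi_j\|^2_{g_j}<1$.

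Let $\psi$ be a representative of $F$ pulled back from a compactly supported form on $D^2$. For a product metric on $U$ in which $\Sigma$ has small area, $4k\|\psi\|^2<1$. Let $g_j^*$ equal $g_j$ outside $U$ and equal this product metric on the support of $\psi$. The segments from $g_0$ to $g_0^*$, from $g_0^*$ to $g_1^*$, and from $g_1^*$ to $g_1$ consist of $F$-small metrics, as is shown by $\phi_0$, $\psi$ and $\phi_1$ respectively. ∎

The usual cobordism argument uses $b^+>1$ only to avoid reducibles. Hence all good $F$-small metrics give the same polynomial $D^w_{X,F}$. We set it equal to zero in degrees for which there is no moduli space.

## 3. Instantons and quasiconformal maps.

The aim of this section is the following result.

**Proposition 3.1.** *Let $f\colon X\to X'$ be a quasiconformal homeomorphism of smooth 4-manifolds, and use it to identify their homology. If $b^+>1$, then $D^w_X=\pm D^w_{X'}$ in each degree. If $F^2=0$ and $w\cdot F$ is odd, then $D^w_{X,F}=\pm D^w_{X',F}$ in each degree.*

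We pull back a good metric from $X'$ and approximate the resulting conformal structure by smooth ones on $X$. The estimates are those of Donaldson and Sullivan [7]. They are simpler here, since we can use the Sobolev spaces of the smooth manifold $X$.

**Linear theory.** Fix a smooth metric on $X$ and a number $\lambda<1$. By a *conformal structure* we mean a measurable bundle map $\beta\colon\Lambda^-\to\Lambda^+$ of pointwise operator norm at most $\lambda$. Its anti-self-dual forms are the kernel of
$$P_\beta=\pi^+-\beta\pi^-.$$
A smooth $\beta$ is the conformal class of a smooth metric.

Let $T$ be the pseudodifferential operator of order zero on $\Omega^+$ which kills harmonic forms and satisfies $T(d^+a)=d^-a$. By Stokes' theorem its $L^2$ norm is $1$. By Riesz–Thorin interpolation we can fix $p\in(2,3)$ with $\lambda\|T\|_{L^p}<1$. Then
$$P_\beta\, da=(1-\beta T)d^+a,$$
and $1-\beta T$ is invertible on $L^r$ for $r=2,p$, uniformly in $\beta$.

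For a $W^{1,p}$ connection $A$, put $L_{A,\beta}=d_A^*\oplus P_\beta d_A$. A partition of unity and the estimate for $d^*\oplus d^+$ give
$$\|a\|_{W^{1,r}}\le C_A\bigl(\|L_{A,\beta}a\|_{L^r}+\|a\|_{L^r}\bigr),\qquad r=2,p,\tag{1}$$
with $C_A$ independent of $\beta$. The path $L_{A,t\beta}$, $0\le t\le1$, now shows that $L_{A,\beta}\colon W^{1,r}\to L^r$ is Fredholm of index $2d$. It also carries Donaldson's orientation of $\det L_{A,0}$ to an orientation of $\det L_{A,\beta}$. Since the indices for $r=2$ and $r=p$ agree, so do the kernels and cokernels.

Let $M_k(\beta)$ be the space of $W^{1,p}$ solutions of $P_\beta F_A=0$, modulo $W^{2,p}$ gauge transformations. Define $\overline M(\beta)$ as before. A solution is *regular* if $P_\beta d_A$ is onto. For smooth $\beta$ these are the usual notions.

**Lemma 3.2.** *There is an $\varepsilon>0$ with the following property. Let $A$ be a $W^{1,2}$ connection matrix on a ball $B\subset X$, with $d^*A=0$, $P_\beta F_A=0$ and $\|A\|_{L^4}<\varepsilon$. Then $A$ is $W^{1,p}$ on every smaller ball, with a bound independent of $A$ and $\beta$.*

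*Proof.* Let $\chi$ be a cutoff function in $B$, and extend $A$ by zero. The form $a=\chi A$ satisfies
$$d^*a=-\iota_{\nabla\chi}A,\qquad P_\beta\bigl(da+\tfrac12[A\wedge a]\bigr)=P_\beta(d\chi\wedge A),$$
and the right sides are bounded in $L^4$. Let $\Pi$ be the projection onto harmonic 1-forms, and let $c$ and $h$ range over constants and self-dual harmonic forms. The operator
$$(a,c,h)\longmapsto\bigl(d^*a+c,\ (1-\beta T)(d^+a+h),\ \Pi a\bigr)$$
is an isomorphism from $W^{1,r}$ to $L^r$ for $r=2,p$, with uniformly bounded inverse. The extra term $P_\beta[A\wedge a]$ has operator norm at most $C\varepsilon$ in both cases. So there is a bounded $W^{1,p}$ solution, and by uniqueness in $W^{1,2}$ it is $(\chi A,0,0)$. ∎

**Varying the conformal structure.** Suppose that $\beta_n\to\beta_\infty=\beta$ almost everywhere. Put
$$\overline{\mathcal M}=\coprod_{1\le n\le\infty}\overline M(\beta_n),\qquad \mathcal M=\coprod_{1\le n\le\infty}M_k(\beta_n).$$
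We give $\overline{\mathcal M}$ the metrizable Uhlenbeck topology, as in [6, §4.4]. Thus a sequence converges if its indices converge in $\mathbb N\cup\{\infty\}$, its measures $\frac1{8\pi^2}\operatorname{tr}F_A^2+\sum\delta_{x_i}$ converge weakly, and its connections converge modulo gauge in $W^{1,p}_{\rm loc}$ away from the limiting bubbles.

**Lemma 3.3.** *The space $\overline{\mathcal M}$ is compact.*

*Proof.* It suffices to treat a sequence $A_n\in M_k(\beta_n)$. The equation gives the pointwise bound
$$|F_{A_n}|^2\le\frac{1+\lambda^2}{1-\lambda^2}\bigl(|F_{A_n}^-|^2-|F_{A_n}^+|^2\bigr).$$
Thus the energy density is comparable to the Chern–Weil density, and the energy is bounded. After passing to a subsequence, every point outside a finite set has a ball on which the energy is eventually small.

On such a ball, Uhlenbeck's theorem [31] and (3.2) give Coulomb gauges in which $A_n$ is bounded in $W^{1,p}_{\rm loc}$. A subsequence converges weakly in $W^{1,p}$, and strongly in $L^{2p}$, to a solution $A$ of $P_\beta F_A=0$. Moreover
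$$P_{\beta_n}d(A_n-A)=(\beta_n-\beta)F_A^--P_{\beta_n}(A_n\wedge A_n-A\wedge A)$$
tends to zero in $L^p$, by dominated convergence. By (1) the convergence is strong in $W^{1,p}_{\rm loc}$. Since $p>2$, the local gauges can be patched as in [31].

A $W^{1,2}_{\rm loc}$ connection of finite energy on a punctured 4-ball is gauge equivalent, near the puncture, to a $W^{1,2}$ connection on the ball [32]. Putting the latter in Coulomb gauge and applying (3.2), we extend $A$ over the finite set. The mass lost at each point of this set is an integer, because the Chern–Simons invariants of a small sphere around it converge. It is positive by the pointwise bound. ∎

**Lemma 3.4.** *Let $A\in M_k(\beta)$ be irreducible and regular. Then $A$ has a neighborhood in $\mathcal M$ of the form $B^{2d}\times\{n_0\le n\le\infty\}$, and the orientation of $M_k(\beta_n)$ in this chart does not depend on $n$.*

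*Proof.* Choose $\pi\colon W^{1,p}\to\mathbb R^{2d}$, given by pairing with smooth forms, such that $L_{A,\beta}\oplus\pi$ is invertible. We claim that $L_{A,\beta_n}\oplus\pi$ is invertible for large $n$, with uniformly bounded inverse.

If not, since the index is zero, there is a subsequence of unit vectors $a_n$ whose images tend to zero. We may assume that $a_n\to a$ weakly in $W^{1,p}$. For each test form $\phi$ we have $\beta_n^*\phi\to\beta^*\phi$ in the dual of $L^p$. Hence $(L_{A,\beta}\oplus\pi)a=0$, so $a=0$. But then $a_n\to0$ in $L^p$, contradicting (1).

In the slice $d_A^*a=0$ we must solve
$$P_{\beta_n}(d_Aa+a\wedge a)=-P_{\beta_n}F_A,\qquad\pi a=y.$$
The term $P_{\beta_n}F_A$ tends to zero in $L^p$. For small $y$ and large $n$, the contraction principle gives a unique small solution, continuous in $(y,n)$. This is the chart.

To compare orientations, choose a finite-dimensional $V\subset L^p$ which spans the cokernel of $L_{A,t\beta}$ for all $t\in[0,1]$. Choose a path $\pi_t\colon W^{1,p}\oplus V\to\mathbb R^{2d}\oplus V$, with $\pi_1=\pi\oplus1$, such that
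$$(a,v)\longmapsto\bigl(L_{A,t\beta}a+v,\ \pi_t(a,v)\bigr)$$
is invertible for all $t$. The argument above, applied to a convergent sequence $t_n$, shows that this stays true with $\beta_n$ in place of $\beta$ for large $n$.

These operators trivialize the determinant lines along both paths, and the two trivializations coincide at $t=0$. So $\pi$ has the same sign on $\ker L_{A,\beta_n}$ as on $\ker L_{A,\beta}$. The linearizations at nearby solutions are close in norm to $L_{A,\beta_n}$, so the sign is the same throughout the chart. ∎

**Pulling back.** We use the following facts about a quasiconformal map $f$ [13], [7].

- It is differentiable almost everywhere, with positive Jacobian.
- Pullback is an isomorphism on $W^{1,4}$ functions, $L^4$ one-forms and $L^2$ two-forms. It commutes with $d$ and induces the usual map on cohomology.
- For every $s>4$ there is an $s'>4$ such that pullback is bounded from $L^s$ to $L^{s'}$ on one-forms, and from $L^{s/2}$ to $L^{s'/2}$ on two-forms.

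Let $g'$ be a good metric on $X'$. Its pullback is a conformal structure $\beta$ on $X$, and we choose $\lambda$ with $\|\beta\|_\infty<\lambda<1$.

**Lemma 3.5.** *Pullback induces a homeomorphism $\Phi\colon\overline M(g')\to\overline M(\beta)$ which respects the bubbles and the universal bundles. All points of $M_{k-j}(\beta)$ are irreducible and regular. The map $M_k(g')\to M_k(\beta)$ either preserves orientation everywhere or reverses it everywhere.*

*Proof.* Call a connection *rough* if it is in $L^s$ with curvature in $L^{s/2}$, for some $s>4$. Call a gauge transformation rough if it is in $W^{1,s}$ for some $s>4$. Identify the bundles on $X$ with the pullbacks of those on $X'$ by $W^{1,s}$ isomorphisms. Then the rough objects on the two manifolds are the same.

*The homeomorphism.* Let $A$ be a rough instanton. On a small ball, rescaled to unit size, $A$ is small in $L^s$. The implicit function theorem, applied to $\xi\mapsto d^*(e^\xi(A))$ from $W_0^{1,s}$ to $W^{-1,s}$, gives a gauge in which $A$ is small and coclosed. Then $dA\in L^2$, so $A\in W^{1,2}_{\rm loc}$. By (3.2) it is $W^{1,p}$ if we work on $X$. It is smooth if we work on $X'$.

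A rough gauge transformation between $W^{1,p}$ connections is $W^{2,p}$, and one between smooth connections is smooth. So the local gauges patch, and both moduli spaces are equal to the set of rough instantons modulo rough gauge transformations. This defines a bijection $\Phi$, which preserves irreducibility.

Suppose that $m_n\to m$ in $\overline M(g')$. By (3.3) we may assume that $\Phi(m_n)$ converges. Away from a finite set, the connections then converge in $L^s_{\rm loc}$, for some $s>4$, in two sequences of gauges. The transformations relating these gauges are bounded in $W^{1,s}_{\rm loc}$, so a subsequence converges locally uniformly. Hence the two limit connections are equivalent. The Chern–Weil measures correspond under $f$, so the bubbles do as well. Thus $\Phi$ is continuous, and by compactness it is a homeomorphism. The same argument, with a frame at a point carried along, identifies the universal bundles.

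*The determinant lines.* The spaces
$$V^0=W^{1,4}(\mathfrak g),\qquad V^1=\{a\in L^4:\ d_Aa\in L^2\},\qquad V^2=L^2(\Lambda^2\otimes\mathfrak g)/\ker P_\beta$$
are the same on $X$ and $X'$, and do not depend on the rough connection $A$. We have bounded maps $d_A\colon V^0\to V^1$ and $d_A^+\colon V^1\to V^2$, and their composite is compact.

Call a bounded operator $G\colon L^4\to V^0$ a *gauge condition* if $Gd_A-1$ is compact. This does not depend on $A$. For $t>0$, the operators
$$G=(t+d_A^*d_A)^{-1}d_A^*\tag{2}$$
are gauge conditions, whether formed with a smooth connection on $X'$ or with a $W^{1,p}$ connection on $X$. If $A$ is irreducible we may also take $t=0$.

We claim that $G\oplus d_A^+\colon V^1\to V^0\oplus V^2$ is Fredholm for every rough $A$ and every gauge condition $G$. Let $S\subset V^1$ be the kernel of one operator (2) formed on $X'$. It is a Coulomb slice in $W^{1,2}(X')$. On $S$ the operator $d_A^+$ is a compact perturbation of a smooth one, and so it is Fredholm. The map $V^0\oplus S\to V^1$ given by $(\xi,a)\mapsto d_A\xi+a$ is also Fredholm. Its composite with $G\oplus d_A^+$ is, modulo compact operators, triangular with diagonal entries $1$ and $d_A^+|_S$. This proves the claim.

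The operators $G\oplus d_A^+$ form a convex set, so we may orient their determinant lines coherently. For the choices (2), the kernel and cokernel are those of the usual deformation operator on $X'$, or of $L_{A,\beta}$ on $X$. This is because $a\in V^1$ and $d_A^*a\in L^2$ imply $a\in W^{1,2}$, and because $L^2$ is dense in $W^{-1,4}$. Hence our orientation agrees with that of $X'$ up to one overall sign, and likewise with that of $X$.

Rough gauge transformations act on the convex set by conjugation. Each is joined by a path to one which is smooth on $X'$. By [3], they therefore preserve the orientation.

Now let $A$ be an irreducible instanton. For every $G$ in the convex set of gauge conditions with $Gd_A=1$, the cokernel is $V^2/d_A^+V^1$ and the kernel is identified with $H^1_A=\ker d_A^+/\operatorname{im}d_A$. It follows that regularity means the same on $X$ and $X'$, and that the two orientations of $H^1_A$ differ by a sign independent of $A$.

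Finally, take a smooth chart $y\mapsto A_y$ of $M_k(g')$. Its pullback is smooth as a map into $L^s$ for some $s>4$. The implicit function theorem in $L^s$ puts it, smoothly in $y$, in the Coulomb slice through a $W^{1,p}$ representative of $\Phi(A_0)$. By local uniqueness and the continuity of $\Phi$, the result is the $W^{1,p}$ representative of $\Phi(A_y)$ in that slice. So $\Phi$ is differentiable in the chart of (3.4), and its derivative is the identification of the spaces $H^1_A$. ∎

*Proof of Proposition 3.1.* Choose a good metric $g'$ on $X'$, which in the second case is $F$-small. By mollifying $\beta$ and perturbing, we find good metrics $g_n$ on $X$ whose conformal structures satisfy $|\beta_n|\le\lambda$ and $\beta_n\to\beta$ almost everywhere.

The $L^2$ norm of a 2-form is conformally invariant. So if $\phi$ is the $g'$-harmonic representative of $F$, then $\|f^*\phi\|_{g_n}\to\|\phi\|_{g'}$ by dominated convergence. Thus in the second case $g_n$ is $F$-small for large $n$.

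Take a standard system on $X'$, with sets $T_i'$. By (3.5) it gives an admissible system $(s_i)$ on $\overline M(\beta)$ for the sets $T_i=f^{-1}(T_i')$, with Euler number $\pm4^dD^w_{g'}(h_1\cdots h_d)$. The line bundles are defined on $\overline{\mathcal M}-C(T_i)$, and we extend the $s_i$ there by Tietze's theorem.

The complement $Z$ of $\bigcup_i\{s_i\neq0\}$ in $\overline{\mathcal M}$ is compact by (3.3). Its part over $n=\infty$ is covered by finitely many of the charts (3.4). After we discard finitely many $n$, these charts cover $Z$. In particular the system is admissible for each remaining $n$.

The Euler class of $(s_i)$ lies in the compactly supported Čech cohomology $H^{2d}_c$ of the union of the charts. This is the top degree, so by the Mayer–Vietoris sequence it is a sum of classes supported in single charts. By (3.4), each of these has the same integral over $M_k(\beta_n)$ as over $M_k(\beta)$ for large $n$. Lemma 2.1 now gives
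$$D^w_{g_n}(h_1\cdots h_d)=\pm D^w_{g'}(h_1\cdots h_d),$$
with the sign of (3.5). ∎

We shall also need to blow up.

**Lemma 3.6.** *For every $m$ there is a quasiconformal homeomorphism $X\#m\overline{\mathbb{CP}}{}^2\to X'\#m\overline{\mathbb{CP}}{}^2$ inducing $f_*\oplus1$ on homology.*

*Proof.* Choose a point where $f$ has an invertible derivative, and charts in which $f(0)=0$ and $Df(0)=1$. As $r\to0$, the maps $f(rx)/r$ tend uniformly to the inclusion on the ball of radius $4$.

Sullivan's deformation theorem [28], [30, §3] says that a quasiconformal embedding of this ball which is sufficiently close to the inclusion can be changed inside radius $3$ to a quasiconformal embedding which is the identity inside radius $1$. So we may alter $f$ within a ball to make it a diffeomorphism on a smaller ball. We form the connected sums there. ∎

## 4. Lefschetz pencils and the adjunction inequality.

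From now on $g$ denotes a genus. For a manifold $Z$ as in Section 2, and a class $F$ with $F^2=0$ and $w\cdot F$ odd, define
$$\rho_Z(F)=\limsup_{d\to\infty}\bigl|D^w_{Z,F}(F^d)\bigr|^{1/d}.$$
By (3.1), this number is a quasiconformal invariant.

**Proposition 4.1.** *If $F$ is represented by a smooth connected surface $\Sigma$ of genus $g\ge1$, then $\rho_Z(F)\le2g-2$. Equality holds if $g\ge2$ and $\Sigma$ is the fiber of a relatively minimal Lefschetz fibration $Z\to S^2$.*

*Proof.* Let $Z^\circ$ be the complement of a tube around $\Sigma$. By (2.2) we may compute with a long neck. The gluing theorem for instanton Floer homology (see [21], [16, §7]) gives
$$D^w_{Z,F}(F^d)=\bigl\langle\mu(\Sigma)^d\phi(\Sigma\times D^2),\ \phi(Z^\circ)\bigr\rangle.$$
Here the relative invariants $\phi$ lie in the finite-dimensional, $\mathbb Z/8$-graded space $I_*(\Sigma\times S^1)_w$ and in its dual.

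By Muñoz's calculation [21], in the form given in [16, Propositions 7.1 and 7.4], the eigenvalues of $\mu(\Sigma)$ are $i^r(2j)$ with $0\le j\le g-1$ and $0\le r\le3$. For $g\ge2$, the four generalized eigenspaces with $j=g-1$ are one-dimensional. The inequality follows.

The relative invariants are homogeneous, and $\mu(\Sigma)$ shifts degree by two. So the components of a relative invariant in these four lines are either all zero or all nonzero. In the second case call the invariant *large*. For any closed manifold cut along $\Sigma\times S^1$, we have $\rho=2g-2$ exactly when both relative invariants are large.

For a relatively minimal Lefschetz fibration with $b_1=0$ and $b^+>1$, and any $w$ odd on the fiber, the equality $\rho=2g-2$ is a theorem of Kronheimer–Mrowka and Sivek [26, Theorem 1.2 and §8]. We reduce to this case as in [26, §4].

Let $B$ be a genus $g$ Lefschetz fibration with a section, whose vanishing cycles are nonseparating and generate $H_1(\Sigma;\mathbb Z)$. The fiber sum $Z^+=Z^\circ\cup B^\circ$ has $b_1=0$. After replacing $B$ by its fiber sum with itself, it also has $b^+>1$. Since $H^3(Z^+,Z^\circ)=H_1(B^\circ)=0$, the class $w|_{Z^\circ}$ extends to $Z^+$.

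Cutting $Z^+$ along $\partial Z^\circ$ shows that $\phi(Z^\circ)$ is large. Cutting it around a fiber shows that $\phi(\Sigma\times D^2)$ is large. Hence $\rho_Z(F)=2g-2$. ∎

We recall two theorems of Donaldson [4], [5]. Suppose that $(X,\omega)$ is symplectic and that $[\omega]$ is the image of an integral class $h$. For large $N$, the class $H=Nh$ is represented by a connected symplectic surface, which we call a *Donaldson divisor*. Its genus satisfies
$$2g-2=H^2+K\cdot H.$$
Moreover $H$ is the class of a symplectic Lefschetz pencil. For large even $N$ the fibers may be taken irreducible [27].

Blowing up the $m=H^2$ base points gives a relatively minimal Lefschetz fibration on $Z=X\#m\overline{\mathbb{CP}}{}^2$. Its fiber class and canonical class are
$$F=H-\sum_{i=1}^me_i,\qquad K_Z=K+\sum_{i=1}^me_i.$$
We take $w=e_1$, which is odd both on $F$ and on the sphere $e_1$. In the situation of (1.3), put $Z_1=Y\#m\overline{\mathbb{CP}}{}^2$. We identify the homology of $Z_1$ with that of $Z$ by the quasiconformal map of (3.6).

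*Proof of Theorem 1.3.* Smoothing $N$ transverse copies of $\Sigma$ gives a connected surface $\Sigma_N$ in the class $N[\Sigma]$, with
$$2g(\Sigma_N)-2-\Sigma_N^2=N\bigl(2g(\Sigma)-2-\Sigma^2\bigr).\tag{3}$$
Its genus is positive for large $N$.

**The case of the symplectic class.** Take $h=f_*[\Sigma]$. The proper transform of $\Sigma_N$ represents $F$ in $Z_1$. By (4.1) and (3.1),
$$H^2+K\cdot H=\rho_Z(F)=\rho_{Z_1}(F)\le2g(\Sigma_N)-2.$$
By (3), this is the required inequality.

**The case $b^+>1$.** By (3) we may assume that $g(\Sigma)\ge1$. After perturbing and rescaling $\omega$, we may assume that its class is integral. Fix a Donaldson divisor $C\subset X$. Choose the pencil so that $m\ge\Sigma^2$ and $H\cdot C>2K\cdot C$.

We use Muñoz's structure theorem [22, Theorem 6], which allows any $b_1$ and does not assume simple type. It attaches to a smooth manifold with $b^+>1$ a finite set of integral classes $L$, the *basic classes*, which is stable under change of sign. On the cone $\mathcal N$ of real classes $x$ with $x^2=0$, it gives
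$$\sum_dD^w_Z(x^d)\frac{t^d}{d!}=\sum_L\bigl(p_L(tx)e^{tL\cdot x}+q_L(tx)e^{itL\cdot x}\bigr),\tag{4}$$
where $p_L$ and $q_L$ are polynomials. Every basic class satisfies
$$|L\cdot S|+S^2\le2g(S)-2\tag{5}$$
for each smooth connected surface $S$ of positive genus such that either $S^2>0$, or $S^2=0$ and $S$ has odd intersection with some class [22, §4], [23].

Let $\nu_Z(x)$ be the maximum of $|L\cdot x|$ over those $L$ for which $p_L$ or $q_L$ is not identically zero on $\mathcal N$. If there are none, put $\nu_Z=0$. The exponential type of (4) is $\limsup|D^w_Z(x^d)|^{1/d}$, and it is at most $\nu_Z(x)$. Equality holds when the numbers $L\cdot x$ are distinct and none of the polynomials which are nonzero on $\mathcal N$ vanishes at $x$. Such $x$ are dense in $\mathcal N$, since $\mathcal N$ is an irreducible indefinite quadric. By (3.1) and continuity,
$$\nu_Z=\nu_{Z_1}\quad\text{on }\mathcal N.$$

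By (4.1), some class $L$ occurring in $\nu_Z$ has, after a change of sign, $L\cdot F\ge K_Z\cdot F$. We show that $L=K_Z$ modulo torsion, by an argument which Sivek [26, §3] attributes to Finashin.

Let $a$ be a rational class with $a\cdot F>0$. Since the fibers are irreducible, for large $n$ the class $a+nF$ contains a symplectic form with canonical class $K_Z$ [14, §10.2]. Applying (5) to its Donaldson divisors gives
$$(K_Z-L)\cdot(a+nF)\ge0.$$
Hence $(K_Z-L)\cdot F=0$, and $(K_Z-L)\cdot a\ge0$ for every such $a$. It follows that $K_Z-L=rF$ with $r\ge0$. Pairing with $e_1$ shows that $r$ is an integer. Applying (5) to $C$ gives $|K\cdot C-rH\cdot C|\le K\cdot C$, so $r=0$.

Finally let $s=\Sigma^2$, and let $S\subset Z_1$ be the proper transform of $\Sigma$ in the class $[\Sigma]-e_1-\dots-e_s$. It has square zero and meets $e_1$ once. Therefore
$$K\cdot f_*[\Sigma]+\Sigma^2=K_Z\cdot S\le\nu_Z(S)=\nu_{Z_1}(S)\le2g(\Sigma)-2.\qquad∎$$

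## 5. The case where $b^+$ is greater than one.

In this section and the next we work in real cohomology. Let $X$ be symplectic and not rational or ruled, with minimal model $(X_0,\omega_0)$. Then $K_0^2\ge0$ and $K_0\cdot\omega_0\ge0$ [29], [20].

For an integral class $S$ of square $-1$, let $R_S(x)=x+2(x\cdot S)S$ be the reflection in $S$. If $S$ is represented by a smooth sphere, then $R_S$ is induced by a diffeomorphism.

**Lemma 5.1.** *Let $\mathcal K$ be a finite set of classes which contains $K$, with $L\cdot K_0\le K_0^2$ for all $L\in\mathcal K$. Let $S$ be an integral class of square $-1$. If $\mathcal K$ is invariant under $R_S$ and all the $R_{E_j}$, then $S=\pm E_j$ for some $j$.*

*Proof.* The number $K\cdot S$ is odd, and we may assume that it is negative. From $R_S(K)\cdot K_0\le K_0^2$ we get $S\cdot K_0\ge0$. Hence $b=S\cdot E_j$ is nonzero for some $j$.

Suppose that $S$ and $E_j$ are linearly independent. On their span, $R_SR_{E_j}$ has determinant $1$ and trace $4b^2-2\ge2$. It acts trivially on the quotient. So all its eigenvalues are positive real numbers, and every periodic vector is fixed. Since $\mathcal K$ is finite, $K$ is fixed. This says that $(K\cdot S)S=(K\cdot E_j)E_j$, a contradiction. ∎

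Now assume that $b^+>1$. For a Kähler surface this is the case $p_g>0$. Let $\mathcal K$ be the set of all pullbacks of canonical classes by quasiconformal homeomorphisms from $X$ to symplectic manifolds. It is invariant under change of sign and under quasiconformal self-homeomorphisms.

Apply (1.3) to Donaldson divisors in $X$. For every $L\in\mathcal K$ and every symplectic form $\omega$ on $X$, with canonical class $K_\omega$, we obtain
$$|L\cdot\omega|\le K_\omega\cdot\omega.$$
This holds first for rational $[\omega]$, and then in general by continuity. Symplectic forms are an open set, so $\mathcal K$ is bounded and hence finite. Letting the sizes of the blowups tend to zero gives
$$|L\cdot\omega_0|\le K_0\cdot\omega_0\tag{6}$$
for every symplectic form $\omega_0$ on $X_0$ with canonical class $K_0$.

By Taubes [29], $K_0$ is represented by an embedded symplectic surface in $X_0$, possibly empty. Its components have nonnegative square, since $X_0$ is minimal. Inflation [17] along them deforms $\omega_0$ to a symplectic form in the class $[\omega_0]+tK_0$, for any $t>0$. So (6) implies
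$$|L\cdot K_0|\le K_0^2.\tag{7}$$

*Proof of Theorem 1.2 for $b^+>1$.* The reflection in $f^*E_i'$ is induced by a quasiconformal self-homeomorphism of $X$. By (5.1), $f^*E_i'=\pm E_j$ for some $j$. By symmetry $\ell=\ell'$. Thus
$$f^*K'=L_0+\sum\pm E_i,$$
where $L_0=f^*K_0'$ lies in $H^2(X_0)$. Since $K^2$ is determined by the Euler number and the signature, $L_0^2=K_0^2$.

If $K_0=0$, then (6) shows that $L_0$ is orthogonal to an open set of classes, so $L_0=0$. The converse holds by symmetry. Hence the Kodaira dimensions agree.

Suppose now that $X$ is Kähler and $K_0\ne0$. By [12], its holomorphic minimal model contains no smooth sphere of square $-1$, so we may take it as $X_0$. Let $\omega_0$ be a Kähler form and $\Omega$ a holomorphic 2-form on $X_0$. The forms $\omega_0+t\operatorname{Re}\Omega$ are symplectic for all real $t$, and $K_0\cdot\Omega=0$. By (6), $L_0\cdot\operatorname{Re}\Omega=0$. So $L_0$ has type $(1,1)$.

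We have $L_0^2=K_0^2\ge0$, and $|L_0\cdot K_0|\le K_0^2$ by (7). The Hodge index theorem gives $L_0=rK_0$. By (6), $|r|\le1$. The same inequality on $X'$ gives $|r|\ge1$. ∎

## 6. The case where $b^+$ is one.

For a Kähler surface this is the case $p_g=0$. The adjunction inequality is now available only for symplectic classes, but there are many of these.

By Li–Liu [19, Theorem 3], together with [18], a class $e$ contains a symplectic form with canonical class $K$ provided that $e^2>0$, $e\cdot\omega_0>0$ and $e\cdot E_i>0$ for all $i$. We may reflect in the $E_i$ and change the sign of the form. Hence every class in
$$\mathcal U=\{e:\ e^2>0,\ \ e\cdot E_i\ne0\text{ for all }i\}$$
contains a symplectic form $\omega$ for which $K_\omega\cdot e$ equals
$$\sigma_X(e)=|K_0\cdot e|+\sum_i|E_i\cdot e|.$$
Here we have used that $K_0$ is nonnegative on the component of $\{e^2>0\}$ containing $\omega_0$.

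**Lemma 6.1.** *Let $\omega$ and $\omega'$ be symplectic forms on $X$ and $X'$ such that $e=[\omega]=f^*[\omega']$ is rational. Then $K_\omega\cdot e=f^*K_{\omega'}\cdot e$.*

*Proof.* Apply (1.3) to $f$ and a Donaldson divisor of $\omega$. This gives $K_\omega\cdot e\ge f^*K_{\omega'}\cdot e$. Now exchange $X$ and $X'$. ∎

*Proof of Theorem 1.2 for $b^+=1$.* Identify the cohomology of $X$ and $X'$ by $f$. If $X'$ were rational or ruled, it would have a symplectic form with $K_{\omega'}\cdot\omega'<0$. After a perturbation, the class of this form is a rational point of $\mathcal U$. This contradicts (6.1), since $\sigma_X\ge0$.

So $\sigma_{X'}$ is defined. By (6.1) and continuity, $\sigma_X=\sigma_{X'}$ on the cone $\{e^2>0\}$. The function $|K_0\cdot e|$ is linear on each component of this cone. Therefore $\sigma_X$ fails to be differentiable exactly along the hyperplanes $E_i^\perp$, each of which meets the cone.

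Thus $X$ and $X'$ have the same set of hyperplanes. The classes $E_i$ and $E_i'$ all have square $-1$, so $\ell=\ell'$ and $E_i'=\pm E_i$ after renumbering. Subtracting these terms gives $|K_0\cdot e|=|K_0'\cdot e|$ on an open set. Hence $K_0'=\pm K_0$. ∎

*Proof of Corollary 1.5.* Let $S$ be the class of the generator. The reflection $R_S$ is induced by a quasiconformal self-homeomorphism of $X$. If $b^+>1$, apply (5.1) to the set $\mathcal K$ of Section 5. If $b^+=1$, apply it to the set of classes $\pm K_0+\sum\pm E_i$, which is invariant by (1.2). ∎

## 7. Torsion and the plurigenera.

*Proof of Theorem 1.1.* The surface $X'$ is Kähler, since its first Betti number is even. By [12], a Kähler surface of nonnegative Kodaira dimension is not diffeomorphic to a rational or ruled surface, and its minimal model is symplectically minimal. So the statements modulo torsion are contained in (1.2).

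Suppose that $b_1(X)=0$. Let $q\colon\hat X\to X$ be the universal abelian cover, which is finite. The map $f$ lifts to a quasiconformal homeomorphism $\hat f\colon\hat X\to\hat X'$. The corresponding cover of $X_0$ has nef canonical class, so the exceptional curves of $\hat X$ are the lifts of those of $X$. The same holds for $\hat X'$.

Apply (1.2) to $\hat f$ and push forward. We find that $f^*E_i'=\pm E_i+q_*t$, where $t$ is a torsion class in $H^2(\hat X;\mathbb Z)$.

The torsion subgroup of $H^2$ is $\operatorname{Ext}(H_1,\mathbb Z)$. On it, $q_*$ is induced by the transfer $H_1(X)\to H_1(\hat X)$. For a finitely generated group with finite abelianization, the transfer to the commutator subgroup is zero. This is the group-theoretic principal ideal theorem [1, Chapter XIII]. Hence $q_*t=0$.

Finally, $f$ preserves $w_2$, which is the reduction of $K$ modulo $2$. So the torsion class $f^*K_0'\mp K_0$ is divisible by $2$. ∎

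*Proof of Corollary 1.4.* The Kodaira dimensions agree by (1.1), and $P_1=p_g$ is determined by $b^+$. For rational and ruled surfaces all plurigenera vanish. In Kodaira dimension zero they are determined by the order of the canonical bundle of $X_0$, and hence by the fundamental group. For surfaces of general type and $n\ge2$,
$$P_n=\binom n2K_0^2+\chi(\mathcal O_X),$$
and we apply (1.1).

In Kodaira dimension one, the plurigenera are determined by $\chi(\mathcal O_X)$, the genus of the base and the multiplicities of the fibers [11, Chapter I]. The fundamental group determines the last two unless it is finite cyclic [11, Chapter II]. In the finite cyclic case there are two multiplicities $m_1,m_2\ge1$, and passing to the universal cover divides both by the order of the group. So we may assume that $X$ is simply connected.

Write $K_0=\delta\kappa$, where $\kappa$ is primitive and
$$\delta=(p_g+1)m_1m_2-m_1-m_2>0.$$
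By (1.1), $f$ preserves $\delta$, $\pm\kappa$ and the lattice $H^2(X_0;\mathbb Z)$. By (3.1) and the blowup formula [8], it also preserves the Donaldson polynomials of $X_0$ up to sign. For $p_g=0$ we mean the polynomials $D^w_{X_0,\kappa}$. For $p_g>0$ we may allow $w=0$, by blowing up once more and using $D^{0}(z)=\pm D^{e}(ze)$.

These invariants are polynomials in $\kappa$ and the intersection form $Q$. We take their coefficients from [10, Part I, §1].

If $p_g>0$, the coefficient of the highest power of $Q$ in an $SU(2)$ polynomial of large degree is a universal nonzero multiple of $(m_1m_2)^{p_g}$. Together with $\delta$, this determines $\{m_1,m_2\}$.

If $p_g=0$, then $m_1,m_2\ge2$ and $\delta+1=(m_1-1)(m_2-1)$. Choose $w$ with $w\cdot\kappa=1$ and $w^2\equiv3\bmod4$. The polynomial of degree two is $aQ+b\kappa^2$. If $m_1$ is even, then $a=m_2$. If both multiplicities are odd, then $a=1$ and $b+1=(m_1^2-1)(m_2^2-1)$. So $|a|$ distinguishes the two cases, and in each case we recover $\{m_1,m_2\}$. ∎

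## 8. Some open questions.

**Torsion.** The statement one would most like is Theorem 1.1 with equality in $H^2(X;\mathbb Z)$ in all cases. We have not proved this. The first open case with $p_g=0$ is a surface of general type with $H_1=\mathbb Z/3$. The proof for diffeomorphisms sees torsion through $\mathrm{Spin}^c$ structures, whereas the adjunction inequality does not see it at all. The integral statement would follow if the Seiberg–Witten invariants themselves were preserved by quasiconformal homeomorphisms. Are they?

**Negative definite summands.** Corollary 1.5 treats only the summand $\overline{\mathbb{CP}}{}^2$, while [12, Theorem 1.2] allows any negative definite manifold $N$. Does that theorem hold for quasiconformal homeomorphisms? Our argument needs the reflection in an exceptional class of $N$ to preserve the Donaldson invariants.

**Quasiconformal surfaces.** In Theorem 1.3 the surface $f(\Sigma)$ is smooth in a second smooth structure defined on all of $X$. Is it enough that a surface in $X$ have a quasiconformally embedded tubular neighborhood? One would need the gluing formula of (4.1) for a complement which is only a quasiconformal manifold.
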